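\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\pf}[1]{\medskip\noindent\textbf{#1}.}
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Anti-concentration of Discrete Wishart Matrices and Large Deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be an $n\times p$ data matrix with $n\le p$, and let $W=XX^T$. For Gaussian entries, the probabilities of rare spectral events can be read off from the density of the Laguerre ensemble. We treat discrete entries, for which no such formula is available. We prove that at most $\exp(Cp^2/\log p)$ matrices over a fixed finite alphabet share the same $W$. If the entries of $W$ are prescribed only to accuracy $\ep\sqrt p$, where $1/p\le\ep\le1/2$, the bound is $\exp(Cp^2/\log(1/\ep))$. Both bounds are optimal up to the constant $C$. It follows that the numbers of Hadamard matrices, symmetric designs and strongly regular graphs of order $n$ are at most $\exp(Cn^2/\log n)$.

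We then determine several large deviation rates at speed $np$. For random signs with $n$ proportional to $p$, the rate for the empirical spectral distribution to approach a point mass is $\log 2$, the largest finite value possible. For every bounded entry law we find the rate of the largest small ball probability of $W$. Finally, an $n\times n$ matrix of random signs is normal with probability $2^{-(1/2+o(1))n^2}$, as conjectured by Deneanu and Vu (2019).
\end{abstract}

\section{Introduction}\label{intro}

Many high-dimensional datasets are discrete. A genotype takes three values, and a survey response or a link in a network often takes two. Such data form an $n\times p$ matrix $X$, with one row for each of the $n$ observations. Many statistics depend on $X$ only through
\[
W=XX^T=\big(\ip{X_a}{X_b}\big)_{1\le a,b\le n},
\]
where $X_1,\dots,X_n$ are the rows of $X$. Examples are the eigenvalues $\lambda_1,\dots,\lambda_n$ of $W$ and the condition number $\kappa_n=(\lambda_{max}/\lambda_{min})^{1/2}$.

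If the entries are independent standard Gaussians, $W$ is a Wishart matrix and its eigenvalues form a Laguerre ensemble. Working from the explicit density, Jiang and Li (2015) approximate this ensemble by a Hermite ensemble when $p\gg n^3$, and in the complex case they find the fluctuations of $\kappa_n$ around $1+2\sqrt{n/p}$. They also prove large deviation principles for the extreme eigenvalues and the empirical distribution of very rectangular ensembles. These complement the results of Ben Arous and Guionnet (1997) and Hiai and Petz (1998).

Much less is known without a density. Large deviations of the largest eigenvalue, at speed $n$, are studied by Guionnet and Husson (2020) and Cook et al (2023). Bordenave and Caputo (2014) treat the empirical distribution for tails heavier than Gaussian, where the speed is below $n^2$. See Guionnet (2022) for a survey. At speed $n^2$, even the simplest event is a classical counting problem. For a square matrix of signs, $\kappa_n=1$ means that $X$ is a Hadamard matrix. A dimension count shows that there are at most $2^{n(n+1)/2}$ of these. The best earlier bound known to us is $2^{(1-c)n^2/2}$ for a small $c>0$, due to Ferber et al (2022).

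This paper has two aims. The first is to determine how concentrated $W$ can be when the entries are discrete. We obtain the following results.

(i) For every matrix $G$, the equation $XX^T=G$ has at most $\exp(Cp^2/\log p)$ solutions over a given finite alphabet. There is also a bound for approximate solutions, and both have the optimal order in the exponent (Theorem \ref{main}, Proposition \ref{sharp} and Corollary \ref{exact}).

(ii) There are at most $\exp(Cn^2/\log n)$ Hadamard matrices of order $n$. The same holds for weighing matrices, symmetric designs and strongly regular graphs (Corollary \ref{hadamard}).

(iii) Every distribution on $\{\pm1\}^p$ can be partitioned, at a small cost in entropy, into regular pieces. The inner product of independent samples from two regular pieces is anti-concentrated unless their covariances are almost orthogonal (Theorem \ref{inner}).

The second aim is to compute large deviation rates. In the Gaussian case the rate function of the empirical distribution is infinite at a point mass. We show that for random signs the rate at $\delta_1$ is exactly $\log 2$ per entry (Theorem \ref{spectrum} and Corollary \ref{rate}). To leading order, making all the eigenvalues nearly equal is therefore as unlikely as prescribing the whole matrix. Theorem \ref{general} is a related statement for any bounded entry law. Theorem \ref{normal} proves the conjecture of Deneanu and Vu (2019) on the probability of normality.

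Section \ref{anti} states the anti-concentration results and their applications, and Section \ref{ldp} states the large deviation results. The proofs are in Sections \ref{proofanti} and \ref{proofldp}, respectively. Some elementary counting facts are collected in the Appendix.

Throughout, $\B=\{x\in\R^p:|x|\le\sqrt p\}$. We write $\|A\|$ and $\|A\|_{\HS}$ for the operator and Hilbert--Schmidt norms. The positive constants $C$ and $c$ may change from line to line. They are absolute, except that they may depend on the alphabet when one is given.

\section{Anti-concentration of Wishart Matrices and Its Applications}\label{anti}

For independent centered entries of unit variance, the off-diagonal entries of $W$ fluctuate on the scale $\sqrt p$. We call a set $J\subset\R$ \emph{$\ep$-thin} if it can be covered by two intervals of length $\ep\sqrt p$. Allowing two intervals will let us include strongly regular graphs.

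\begin{theorem}\label{main}
Let $\X\subset\R$ be finite, $1\le n\le p$ and $1/p\le\ep\le1/2$. Let $J_{ab}$, $1\le a<b\le n$, be $\ep$-thin sets. Then
\[
\#\big\{X\in\X^{n\times p}:\ \ip{X_a}{X_b}\in J_{ab}\ \mbox{for all}\ a<b\big\}\le\exp\Big(\frac{Cp^2}{\log(1/\ep)}\Big),
\]
where $C$ depends on $\X$ only.
\end{theorem}

Together with the trivial bound $|\X|^{np}$, this gives the correct order of the exponent.

\begin{prop}\label{sharp}
Let $\X=\{\pm1\}$, $n\ge1$ and $1/p\le\ep\le1/2$. If $p$ exceeds an absolute constant, there are intervals $J_{ab}$ of length $\ep\sqrt p$ for which the number of matrices counted in Theorem \ref{main} is at least
\[
\exp\Big(c\min\Big\{np,\ \frac{p^2}{\log(1/\ep)}\Big\}\Big).
\]
\end{prop}

\begin{coro}\label{exact}
Let $N(G)$ be the number of $X\in\X^{n\times p}$ with $XX^T=G$. Then $N(G)\le\exp(Cp^2/\log p)$ for all $n\ge1$, $p\ge2$ and $G$. If $\X=\{\pm1\}$ and $p$ is large, then $\log\max_GN(G)$ lies between two constant multiples of $\min\{np,\,p^2/\log p\}$.
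\end{coro}

For sign matrices, then, every value of $W$ determines $X$ up to $o(np)$ bits if and only if $p=o(n\log p)$. In the opposite regime, where $p$ is a large power of $n$, de Launey and Levin (2010) obtain an asymptotic formula for $N(pI)$ by Fourier analysis.

\begin{coro}\label{hadamard}
For $n\ge2$, each of the following families has at most $\exp(Cn^2/\log n)$ members: Hadamard matrices of order $n$, weighing matrices of order $n$, symmetric designs on $n$ points, and strongly regular graphs on $n$ labeled vertices.
\end{coro}

The proof of Theorem \ref{main} rests on an inequality for the inner product of two independent random vectors, each of which may have dependent coordinates. Following work of Chakrabarti and Regev (2012), Rao and Yehudayoff (2022) prove such an inequality for vectors uniform on two subsets of $\{\pm1\}^p$ whose sizes have product at least $2^{(1+c)p}$. Size alone cannot give more, since all vectors $(y,y)$ are orthogonal to all vectors $(z,-z)$. We need to go far below $p/2$ bits per row, and we do so by keeping track of covariances.

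Let $U$ be a random vector taking finitely many values in $\B$. Let $\Sigma$ be its covariance matrix and $\bar U=U-EU$. For $L\ge1$ we say that $U$ is \emph{$L$-regular} if
\begin{equation}\label{reg}
|E(\bar U\,|\,B)|\le L\sqrt r\quad\mbox{and}\quad
\big|E(\bar U^TA\bar U\,|\,B)-\tr(A\Sigma)\big|\le L\big(\sqrt r\,\|A\|_{\HS}+r\|A\|\big)
\end{equation}
for every $r\ge1$, every event $B$ determined by $U$ with $P(B)\ge e^{-r}$, and every symmetric matrix $A$. Regularity is preserved by orthogonal maps.

\begin{theorem}\label{inner}
(i) Let $\mu$ be a finitely supported probability measure on $\B$ and $0<\alpha\le1$. The support of $\mu$ can be partitioned into cells $K$ such that $\sum_K\mu(K)\log(1/\mu(K))\le2\alpha p$ and each conditional law $\mu(\cdot\,|K)$ is $40\alpha^{-2}$-regular.

(ii) Let $p$ exceed an absolute constant and $1\le L\le p^{1/1000}$. Let $U$ and $V$ be independent and $L$-regular, with covariances $\Sigma$ and $\Sigma'$ satisfying $\tr(\Sigma\Sigma')\ge p/L$. Then, for every $\ep\ge p^{-1/1000}$,
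\[
\sup_{t\in\R}P\big(|\ip UV-t|\le\ep\sqrt p\big)\le CL^3\ep .
\]
\end{theorem}

Part (i) is in the spirit of the low-entropy decompositions of Austin (2018) and Eldan (2020). For log-concave vectors, the distribution of $\ip UV$ is studied by Jiang, Lee and Vempala (2020). In part (ii) the vectors have no densities. We raise the characteristic function to a power close to $p$, as one does for bilinear exponential sums. This produces a long sum of independent vectors, which we compare with a Gaussian vector by Lindeberg's method. A related use of Hermite expansions appears in Bonis (2020).

To deduce Theorem \ref{main}, we show that a few well-chosen rows confine all the other rows to small sets. The idea of such a fingerprint comes from Kleitman and Winston (1982) and the container method of Balogh et al (2015) and Saxton and Thomason (2015). We choose the rows by multiplicative reweighting, as in Littlestone and Warmuth (1994).

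\section{Large Deviations for Discrete Random Matrices}\label{ldp}

We begin with the eigenvalues. For independent signs the numbers $(\lambda_i-p)/\sqrt{np}$ are typically of order one. The next result bounds the probability that they are compressed by a factor $\ep$.

\begin{theorem}\label{spectrum}
Let $X$ be uniform on $\{\pm1\}^{n\times p}$ with $n\le p$, and let $1/p\le\ep\le1/2$. Then both
\[
P\Big(\frac1n\sum_{i=1}^n\frac{|\lambda_i-p|}{\sqrt{np}}\le\ep\Big)\quad\mbox{and}\quad
P\Big(\kappa_n\le1+\ep\sqrt{\frac np}\,\Big)
\]
are at most $2^{-np}\exp\big(Cp^2/\log(1/\ep)\big)$.
\end{theorem}

A nonempty event has probability at least $2^{-np}$. So if $n\log(1/\ep)\gg p$, each of these events is either empty or has probability $2^{-(1-o(1))np}$. Both are nonempty whenever a Hadamard matrix of order $p$ exists.

\begin{coro}\label{rate}
Let $X$ be uniform on $\{\pm1\}^{n\times p}$, where $n\le p$ and $n/p\to\gamma\in(0,1]$. Set $\hat\mu_n=\frac1n\sum_{i=1}^n\delta_{\lambda_i/p}$, and let $O_\ep$ be the open ball of radius $\ep$ around $\delta_1$ in the Prohorov distance. Then
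\[
\lim_{\ep\downarrow0}\liminf_{n\to\infty}\frac{\log P(\hat\mu_n\in O_\ep)}{np}
=\lim_{\ep\downarrow0}\limsup_{n\to\infty}\frac{\log P(\hat\mu_n\in O_\ep)}{np}=-\log2 .
\]
\end{coro}

Cugliandolo et al (1995) study sign matrices with energy $\tr W^2$ as a model of a glass, and they describe its lowest states as crystals of very small entropy. Theorem \ref{spectrum} proves that the entropy per entry tends to zero as the normalized energy $\tr W^2/(np^2)$ decreases to $1$.

For a general entry law, the number $1/2$ is replaced by the largest atom.

\begin{theorem}\label{general}
Let the entries of $X$ be independent with a fixed law $\nu$ on $[-1,1]$, and set $\rho=\max_t\nu(\{t\})$. Let $p\to\infty$, $n=n_p\le p$ and $\ep=\ep_p\in[1/p,1/2]$. If $n\log(1/\ep)/p\to\infty$, then
\[
\sup_GP\Big(\max_{a\ne b}|W_{ab}-G_{ab}|\le\ep\sqrt p\Big)=(\rho+o(1))^{np},
\]
where the supremum is over all deterministic $n\times n$ matrices $G$.
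\end{theorem}

For signs, Proposition \ref{sharp} shows that the condition $n\log(1/\ep)/p\to\infty$ is also necessary.

Our last result compares the two Wishart matrices of a square matrix.

\begin{theorem}\label{normal}
If $X$ is uniform on $\{\pm1\}^{n\times n}$, then $P(XX^T=X^TX)=2^{-(1/2+o(1))n^2}$ as $n\to\infty$.
\end{theorem}

The lower bound comes from symmetric matrices. Deneanu and Vu (2019) conjecture that it is sharp and prove the upper bound $2^{-(0.302+o(1))n^2}$. Ferber et al (2022) improve that exponent slightly.

Two questions remain open. We do not obtain a full large deviation principle for $\hat\mu_n$. Also, while Corollary \ref{exact} is optimal for the worst $G$, the true number of Hadamard matrices is expected to be far below our bound.

\section{Proofs of Results in Section \ref{anti}}\label{proofanti}

Let $U$ be $L$-regular. Applying (\ref{reg}) to a tail event shows that, for $r\ge1$, $u\in\R^p$ and symmetric $A$,
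\begin{align}
&P\big(\ip u{\bar U}>L\sqrt r\,|u|\big)\le e^{-r},\label{tail1}\\
&P\big(\bar U^TA\bar U<\tr(A\Sigma)-L(\sqrt r\,\|A\|_{\HS}+r\|A\|)\big)\le e^{-r}.\label{tail2}
\end{align}
Integrating (\ref{tail1}) and using $U\in\B$, we also have
\begin{equation}\label{norms}
\|\Sigma\|\le2L^2,\qquad \tr\Sigma\le p,\qquad\|\Sigma\|_{\HS}\le2L\sqrt p,\qquad|\bar U|\le2\sqrt p .
\end{equation}

Let $Z$ be a standard Gaussian vector in $\R^p$, independent of everything else. Put $\tau=p^{9/20}$ and $F_\tau(u)=EF(u+\tau Z)$. The first lemma compares a regular vector with a Gaussian one.

\begin{lemma}\label{swap}
Let $p$ be large, let $U$ be $L$-regular with $L\le p^{1/1000}$, and let $g\sim N(0,\Sigma)$. For every $1$-Lipschitz function $F:\R^p\to\R$,
\[
Ee^{-F_\tau(\bar U)}\le\exp\big(-EF_\tau(g)+CL^2\big).
\]
\end{lemma}

\pf{Proof} Write $F(\tau Z)=\sum_{j\ge0}f_j(Z)$, where $f_j$ is the component of Hermite degree $j$. The Gaussian Poincar\'e inequality gives $\sum_{j\ge1}Ef_j(Z)^2\le\tau^2$. We have
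\[
F_\tau(u)=E\big[F(\tau Z)\Lambda_u\big],\qquad\Lambda_u=\exp\Big(\frac{\ip uZ}{\tau}-\frac{|u|^2}{2\tau^2}\Big),
\]
and the components of degree $j$ of $\Lambda_u$ and $\Lambda_{u'}$ have inner product $(\ip u{u'}/\tau^2)^j/j!$. Separating the degrees $j\le2$ gives
\[
F_\tau(u)=F_\tau(0)+\ip vu+u^TAu+\mathcal R(u),\qquad|v|\le1,\quad\|A\|_{\HS}\le1/\tau .
\]
Let $\xi$ be a random vector, $\xi'$ an independent copy, and $w=\ip\xi{\xi'}/\tau^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{rem}
|E\mathcal R(\xi)|^2\le\tau^2\sum_{j\ge3}\frac{Ew^j}{j!}\le\tau^2E\big(|w|^3e^{|w|}\big)
\end{equation}
whenever the right side is finite.

Fix $1\le r\le8\sqrt p$ and an event $B$ determined by $U$ with $P(B)\ge e^{-r}$. Set $\omega=L\sqrt{pr}/\tau^2$, which tends to zero uniformly as $p\to\infty$. We claim that
\begin{equation}\label{wtail}
P(|w|>4\omega s)\le4e^{-s},\qquad s\ge1,
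\end{equation}
both when $\xi$ has the law of $\bar U$ given $B$ and when $\xi=g$. In the first case, condition on $\xi'$. Then (\ref{tail1}) and $|\xi'|\le2\sqrt p$ give $P(|\ip\xi{\xi'}|>2L\sqrt{p(r+s)})\le2e^{-s}$. In the second case, $Ee^{t\ip g{g'}}=\det(I-t^2\Sigma^2)^{-1/2}\le2$ for $|t|\le1/(4L\sqrt p)$, by (\ref{norms}). This proves (\ref{wtail}).

In both cases (\ref{rem}) and (\ref{wtail}) yield
\[
|E\mathcal R(\xi)|\le C\tau\omega^{3/2}=CL\sqrt r\cdot L^{1/2}r^{1/4}p^{-3/20}\le CL\sqrt r .
\]
By (\ref{reg}), the linear term has conditional mean at most $L\sqrt r$ in absolute value. The conditional mean of the quadratic term differs from $E(g^TAg)=\tr(A\Sigma)$ by at most $2Lr/\tau\le CL\sqrt r$. Hence $D=EF_\tau(g)-F_\tau(\bar U)$ satisfies $E(D\,|\,B)\le CL\sqrt r$. As $B$ is arbitrary,
\[
P(D>CL\sqrt r)\le e^{-r},\qquad1\le r\le8\sqrt p .
\]
Moreover $D\le E|g|+|\bar U|\le3\sqrt p$. Since $CL\sqrt r\le C^2L^2+r/2$, we get $P(D>C^2L^2+r/2)\le e^{-r}$ for all $r\ge1$. Integrating this bound proves the lemma.\epf

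\pf{Proof of Theorem \ref{inner}} (i) For a nonempty subset $K$ of the support, let $\Sigma_K$ be the covariance of $\mu(\cdot\,|K)$ and
\[
\Phi(K)=\tr\Sigma_K+\log\det(I+\Sigma_K)\in[0,2p].
\]
Choose a partition that minimizes
\[
\sum_K\mu(K)\Big(\log\frac1{\mu(K)}+\alpha\Phi(K)\Big).
\]
Comparison with the trivial partition gives the entropy bound.

Fix a cell $K$. Let $U$ have law $\mu(\cdot\,|K)$, and write $\Sigma=\Sigma_K$. Let $B\subset K$ have conditional probability $w\in[e^{-r},1)$, where $r\ge1$; the case $w=1$ is trivial. The binary entropy of $w$ is at most $2rw$. Splitting $K$ into $B$ and $K\setminus B$ cannot lower the minimum, so
\begin{equation}\label{split}
\Phi(K)-w\Phi(B)-(1-w)\Phi(K\setminus B)\le2rw/\alpha .
\end{equation}
Put $m=E(\bar U|B)$ and $M=E(\bar U\bar U^T|B)$. Let $t_i>-1$ be the eigenvalues of
\[
N=(I+\Sigma)^{-1/2}(M-\Sigma)(I+\Sigma)^{-1/2}.
\]
Since $\Sigma_B=M-mm^T$,
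\[
\Phi(B)\le\Phi(K)+\big[\tr(M-\Sigma)+\tr N\big]-|m|^2-\sum_i\big(t_i-\log(1+t_i)\big).
\]
The same inequality holds for $K\setminus B$. The two bracketed terms, with weights $w$ and $1-w$, add up to zero. Thus (\ref{split}) implies
\[
|m|^2+\sum_i\big(t_i-\log(1+t_i)\big)\le2r/\alpha .
\]
The first inequality in (\ref{reg}) therefore holds with the constant $\sqrt{2/\alpha}$. As in (\ref{norms}), this gives $\|I+\Sigma\|\le5/\alpha$.

Next, $t-\log(1+t)\ge\min\{t^2,|t|\}/4$ for $t>-1$. So $N$ is the sum of a matrix of Hilbert--Schmidt norm at most $\sqrt{8r/\alpha}$ and a matrix of trace norm at most $8r/\alpha$. It follows that
\[
|\tr A(M-\Sigma)|\le\frac5\alpha\Big(\sqrt{\frac{8r}\alpha}\,\|A\|_{\HS}+\frac{8r}\alpha\|A\|\Big),
\]
which proves (i).

(ii) We will show that, for a large absolute constant $C_1$,
\begin{equation}\label{fourier}
\big|Ee^{i\theta\ip UV}\big|\le2e^{-R/(8L)}\quad\mbox{if}\quad\theta=\frac R{\sqrt p}\quad\mbox{and}\quad C_1L^3\le R\le p^{1/1000}.
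\end{equation}
The inequality of Esseen (1966) states that $\sup_tP(|\zeta-t|\le h)\le Ch\int_{-1/h}^{1/h}|Ee^{i\theta\zeta}|\,d\theta$ for any real random variable $\zeta$ and $h>0$. With $h=\ep\sqrt p$, it turns (\ref{fourier}) into the assertion.

\noindent{\it The proof of (\ref{fourier}).} Set
\[
k=\lceil p^{19/20}\rceil,\qquad r=\frac{kR^2}{L},\qquad\psi(s)=Ee^{i\theta\ip sV}\quad(s\in\R^p).
\]
Let $S=\sum_{j=1}^{2k}(-1)^j\bar U_j$, where the $\bar U_j$ are independent copies of $\bar U$. The set
\[
\Omega=\big\{s\in\R^p:|\psi(s)|\ge e^{-kR/(4L)}\big\}
\]
is closed and contains $0$. By Jensen's inequality,
\begin{equation}\label{amp}
\big|Ee^{i\theta\ip UV}\big|^{2k}\le E_V\big|E_Ue^{i\theta\ip UV}\big|^{2k}=E\psi(S)\le e^{-kR/(4L)}+P(S\in\Omega).
\end{equation}

Let $F(s)$ be the distance from $s$ to $\Omega$, and let $\Gamma\sim N(0,2k\Sigma)$. Translates of a $1$-Lipschitz function, and averages of them, are $1$-Lipschitz. We may therefore apply Lemma \ref{swap} to the $2k$ summands of $S$ one at a time, conditionally on those not yet replaced. This gives $Ee^{-F_\tau(S)}\le\exp(-EF_\tau(\Gamma)+CL^2k)$. Since $|F-F_\tau|\le\tau\sqrt p\le k$,
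\begin{equation}\label{hit}
P(S\in\Omega)\le Ee^{-F(S)}\le\exp\big(-EF(\Gamma)+CL^2k\big).
\end{equation}

It remains to show that $\Gamma$ is far from $\Omega$. Let $V'$ be an independent copy of $V$ and
\[
Q=(V-V')^T\Sigma(V-V')=\bar V^T\Sigma\bar V+\bar V'^T\Sigma\bar V'-2\bar V^T\Sigma\bar V'.
\]
Apply (\ref{tail2}) to the first two terms, and apply (\ref{tail1}) to the third conditionally on $V'$. By (\ref{norms}), outside an event of probability $3e^{-r}$,
\[
Q\ge2\tr(\Sigma\Sigma')-CL^3(\sqrt{rp}+r)\ge p/L .
\]
The last step holds for large $p$ because $r\le2p^{0.952}$ and $L\le p^{0.001}$. As $k\theta^2p/L=r$, we obtain
\begin{equation}\label{Q}
Ee^{-k\theta^2Q}\le4e^{-r}.
\end{equation}

Put $\sigma^2=k/(2L)$ and $\tilde\psi(s)=E\exp\big(i\theta\ip sV+\sigma^2\theta^2|V|^2/2\big)$. Then $\psi(s)=E\tilde\psi(s+\sigma Z)$. The density of $s+\sigma Z$ with respect to the law of $s'+\sigma Z$ has second moment $e^{|s-s'|^2/\sigma^2}$. Hence, for all $s$ and $s'$,
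\[
|\psi(s)|^2\le e^{|s-s'|^2/\sigma^2}\,E|\tilde\psi(s'+\sigma Z)|^2 .
\]
Take $s'=\Gamma$, let $s$ be a nearest point of $\Omega$, and average over $\Gamma$. Using $\sigma^2\theta^2p=r/2$ and (\ref{Q}), we get
\[
e^{-r/(2R)}Ee^{-F(\Gamma)^2/\sigma^2}\le E|\tilde\psi(\Gamma+\sigma Z)|^2\le e^{r/2}Ee^{-k\theta^2Q}\le4e^{-r/2}.
\]
Thus $Ee^{-F(\Gamma)^2/\sigma^2}\le e^{-r/4}$, and Jensen's inequality gives
\[
EF(\Gamma)^2\ge\frac{\sigma^2r}4=\frac{k^2R^2}{8L^2}.
\]
By the Gaussian Poincar\'e inequality, the variance of $F(\Gamma)$ is at most $2k\|\Sigma\|\le4kL^2$. So $EF(\Gamma)\ge kR/(3L)$. If $C_1$ is large enough, (\ref{hit}) gives $P(S\in\Omega)\le e^{-kR/(4L)}$. Now (\ref{fourier}) follows from (\ref{amp}).\epf

We next turn Theorem \ref{inner} into a statement about $n$ vectors. A \emph{$(d,\delta)$-tube} is the set of points of $\B$ within distance $\delta\sqrt p$ of a given affine subspace of dimension at most $d$.

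Let $\mu_1,\dots,\mu_n$ be finitely supported probability measures on $\B$. Let $\Theta$ be a symmetric orthogonal $p\times p$ matrix, and let $J_{ab}=J_{ba}$ be $\ep$-thin sets. We call $(X_1,\dots,X_n)$ \emph{feasible} if each $X_b$ is in the support of $\mu_b$ and $\ip{X_a}{\Theta X_b}\in J_{ab}$ for all $a\ne b$. A \emph{fingerprint} of length $T$ is a sequence $(a_t,x_t)_{t\le T}$ with $1\le a_t\le n$ and $x_t$ in the support of $\mu_{a_t}$.

\begin{lemma}\label{finger}
There is an absolute constant $\ep_0>0$ with the following property. Suppose $p^{-1/1000}\le\ep\le\ep_0$ and $\ep^{1/40}\le\delta\le1/4$, and let $T\ge32\delta^{-1}\log n$ be a positive integer. Assume that either
\[
\mbox{(I) $\Theta=I$ and $d=\delta p$,}\qquad\mbox{or}\qquad\mbox{(II) $d=(1/2+\delta)p$.}
\]
Then sets $D_b$ and $E_b$, $1\le b\le n$, can be attached to each fingerprint of length $T$ so that:

(a) $D_b$ is a union of at most $2Te^{\delta p}$ $(d,\delta)$-tubes;

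(b) $E_b$ lies in the support of $\mu_b$ and $\mu_b(E_b)\le\exp\big(-\delta T\log(1/\ep)/3000\big)$;

(c) for every feasible $(X_1,\dots,X_n)$ there are indices $a_1,\dots,a_T$ such that the sets attached to $(a_t,X_{a_t})_{t\le T}$ satisfy $X_b\in D_b\cup E_b$ for all $b$.
\end{lemma}

\pf{Proof} Set $\eta=\ep^{1/40}$ and $d'=\lceil d\rceil$. Note that $p$ is large when $\ep_0$ is small. We describe a procedure that reads a fingerprint and updates probability measures $\pi_1,\dots,\pi_n$, starting from $\pi_b=\mu_b$. All choices in it are made by fixed rules.

\noindent{\it Preparing a step.} Partition the support of each current $\pi_b$ by Theorem \ref{inner}(i) with $\alpha=\eta^3$. Call a cell $K$ \emph{wide} if at least $d'$ eigenvalues of its covariance $\Sigma_K$ exceed $\eta^4$, and \emph{narrow} otherwise.

For a wide cell, fix an orthogonal projection $P_K$ of rank $d'$ with $\Sigma_K\ge\eta^4P_K$. For a narrow cell, there is an affine subspace of dimension at most $d$ from which the mean square distance is at most $\eta^4p$. By Markov's inequality, the corresponding $(d,\delta)$-tube contains all but a fraction $\eta^2$ of the mass of the cell.

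Let $D'_b$ be the union of the tubes of the narrow cells of mass at least $e^{-\delta p}$. There are at most $e^{\delta p}$ of them. By the entropy bound, the cells of smaller mass have total mass at most $2\eta^3/\delta\le2\eta^2$. Let $Y_b$ be the set of points that lie in a narrow cell but not in $D'_b$. Then $\pi_b(Y_b)\le3\eta^2$.

For $a\ne b$, take $x$ in the support of $\pi_a$ and $y$ in the support of $\pi_b$. We say that they are \emph{linked} if they lie in wide cells $K$ and $K'$ with
\begin{equation}\label{link}
\tr(P_K\Theta P_{K'}\Theta)\ge\delta^2p/2,
\end{equation}
and if $\ip x{\Theta y}\in J_{ab}$. This relation is symmetric. With $L=\eta^{-11}\le p^{1/1000}$, all cells are $L$-regular, and (\ref{link}) implies
\[
\tr(\Sigma_K\Theta\Sigma_{K'}\Theta)\ge\eta^{10}p/2\ge p/L .
\]
Applying Theorem \ref{inner}(ii) to each pair of cells gives
\begin{equation}\label{sparse}
(\pi_a\otimes\pi_b)\{\mbox{linked pairs}\}\le C\eta^{-33}\ep\le\eta^4 .
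\end{equation}

\noindent{\it Reading the next pair $(a,x)$.} For $b\ne a$ define two subsets of the support of $\pi_b$. Let $N_b$ be the set of points linked to $x$ if this set has $\pi_b$-mass at most $\eta^2$, and let $N_b$ be empty otherwise. Let $H_b$ be the set of $y$ such that the points linked to $y$ have $\pi_a$-mass greater than $\eta^2$. By (\ref{sparse}), $\pi_b(H_b)\le\eta^2$. Put $N_a=H_a=\emptyset$.

For every $b$, multiply $\pi_b$ by $\eta^{-1/2}$ on $Y_b\cup N_b\cup H_b$ and renormalize. We say that the points of this union are \emph{boosted}. The union has mass at most $5\eta^2$, so the normalizing constant is at most $1+5\eta^{3/2}$.

After $T$ steps, let $D_b$ be the union of the $T$ sets $D'_b$ and of tubes around the points $x_1,\dots,x_T$. Let $E_b$ be the set of $y$ in the support of $\mu_b$ whose final mass satisfies
\[
\pi_b(y)\ge\mu_b(y)\exp\big(\delta T\log(1/\ep)/3000\big).
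\]
Properties (a) and (b) are immediate.

\noindent{\it The proof of (c).} Fix a feasible $(X_1,\dots,X_n)$. We choose the indices one at a time. Once a step has been prepared, call $b$ \emph{active} if it has not been chosen before and $X_b$ belongs to none of the sets $D'_b$ constructed so far. Give an active index the weight $2^{-s_b}$, where $s_b$ is the number of earlier steps at which $X_b$ was boosted. Other indices have weight zero. Say that $a$ \emph{helps} $b$ if $a=b$, or if reading $(a,X_a)$ now would boost $X_b$.

We claim that some $a$ helps indices carrying at least a fraction $\delta/8$ of the total weight. If the indices with $X_b\in Y_b$ carry at least half of the weight, any $a$ will do. Otherwise the remaining active indices carry at least half, and each of their vectors $X_b$ lies in a wide cell. Let $w_b$ be their weights, normalized to have sum one, and let $P_b$ be the projections of their cells.

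In case (I),
\[
\sum_{a,b}w_aw_b\tr(P_aP_b)=\Big\|\sum_aw_aP_a\Big\|_{\HS}^2\ge\frac{d'^2}p,
\]
while $\tr(P_aP_b)\le d'$. So the pairs with $\tr(P_aP_b)\ge d'^2/(2p)$ have $w\otimes w$-mass at least $d'/(2p)\ge\delta/2$, and they satisfy (\ref{link}). In case (II) every pair satisfies (\ref{link}), because two orthogonal projections of rank $d'$ have a product of trace at least $2d'-p\ge2\delta p$.

Suppose that $a\ne b$ satisfy (\ref{link}). By feasibility, $X_a$ and $X_b$ are linked. If the points linked to $X_a$ have $\pi_b$-mass at most $\eta^2$, then reading $(a,X_a)$ puts $X_b$ in $N_b$. If not, reading $(b,X_b)$ puts $X_a$ in $H_a$. Thus one of $a$ and $b$ helps the other. Therefore
\[
\sum_{a,b}w_aw_b\,1\{a\mbox{ helps }b\}\ge\delta/4,
\]
and the claim follows by averaging over $a$.

Choose such an $a$ at every step. The weight of a helped index is at least halved, so the total weight is multiplied by at most $1-\delta/16$. If $X_b\notin D_b$, then $b$ stays active throughout, and at the end $2^{-s_b}\le ne^{-\delta T/16}$. This gives $s_b\ge\delta T/32$. Hence
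\[
\log\frac{\pi_b(X_b)}{\mu_b(X_b)}\ge\frac{\delta T}{64}\log\frac1\eta-5\eta^{3/2}T
\ge\delta T\Big(\frac{\log(1/\ep)}{2560}-5\eta^{1/2}\Big).
\]
For small $\ep_0$ it follows that $X_b\in E_b$.\epf

\pf{Proof of Theorem \ref{main}} We may assume $|\X|\ge2$ and, after scaling down, $\X\subset[-1,1]$. Replacing $\ep$ by $\max\{\ep,p^{-1/1000}\}$ changes $\ell=\log(1/\ep)$ by a factor of at most $1000$. If $\ell$ is bounded, the trivial bound $|\X|^{p^2}$ suffices. So assume that $\ep\ge p^{-1/1000}$ and that $\ep$ is small in terms of $\X$. Then $p$ is large.

Call a product $S_1\times\dots\times S_n$ of nonempty subsets of $\X^p$ an \emph{$h$-box} if $|S_b|\le e^{hp}$ for all $b$. We claim that, for $\ep^{1/80}\le h\le\log|\X|$, the matrices in an $h$-box that satisfy the constraints can be covered by at most
\begin{equation}\label{level}
\exp\big(C\sqrt h\,p^2/\ell\big)
\end{equation}
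$(h/2)$-boxes.

Apply case (I) of Lemma \ref{finger}, with $\mu_b$ uniform on $S_b$ and
\[
\delta=c_1h^{3/2},\qquad T=\Big\lceil\frac{6000\,hp}{\delta\ell}\Big\rceil\le\frac{Cp}{\sqrt h\,\ell}.
\]
Here $c_1$ is a small constant depending on $\X$. The hypotheses of the lemma hold because $\delta\ge c_1\ep^{3/160}\ge\ep^{1/40}$, $hp\ge p^{0.99}$, $\ell\le\log p$ and $n\le p$.

By (b), $\mu_b(E_b)\le e^{-2hp}<1/|S_b|$, so $E_b$ is empty. By (a) and Lemma \ref{count}(i),
\[
|D_b\cap\X^p|\le2T\exp\big(C\delta p\log(1/\delta)\big)\le2Te^{hp/4}\le e^{hp/2},
\]
provided $c_1$ is small. Here we used $\delta\log(1/\delta)\le C\delta^{2/3}$. The number of fingerprints is at most $(ne^{hp})^T\le e^{2hpT}$. With (c), this proves the claim.

Start with the box $\X^{n\times p}$, for which $h=\log|\X|$, and halve $h$ repeatedly until $h<\ep^{1/80}$. The exponents in (\ref{level}) form a geometric series, so we end with at most $\exp(Cp^2/\ell)$ boxes. Each contains at most $\exp(\ep^{1/80}np)\le\exp(Cp^2/\ell)$ matrices.\epf

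\pf{Proof of Proposition \ref{sharp}} Let $\ell=\log(1/\ep)$ and $m=\min\{n,\lfloor p/(30\ell)\rfloor\}$. For large $p$ we have $m\ge1$. By Markov's inequality, at least half of all $m\times p$ sign matrices satisfy $\sum_{a<b}|\ip{X_a}{X_b}|\le m^2\sqrt p$. For these matrices the integers $z_{ab}=\lfloor\ip{X_a}{X_b}/(\ep\sqrt p)\rfloor$ satisfy $\sum_{a<b}|z_{ab}|\le2m^2/\ep$.

By Lemma \ref{count}(iii), there are at most $(16/\ep)^{m^2}\le e^{5\ell m^2}\le2^{mp/4}$ such arrays. So one array is shared by at least $2^{mp/2}$ matrices. Complete each of them to $n$ rows by repeating its first row.\epf

\pf{Proof of Corollary \ref{exact}} If $N(G)>0$, then $G$ is positive semidefinite and has rank at most $p$. The case $G=0$ is trivial. Otherwise choose an index set $S$ of size equal to the rank such that $G_{SS}$ is invertible. In any solution, every row is a linear combination of the rows in $S$, with coefficients determined by $G$. Hence we may assume $n\le p$ and apply Theorem \ref{main} with $\ep=1/p$.

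The lower bound follows from Proposition \ref{sharp} with $\ep=1/p$, since an interval of length $p^{-1/2}$ contains at most one integer.\epf

\pf{Proof of Corollary \ref{hadamard}} Take $\X=\{-1,0,1\}$, $p=n$ and $\ep=1/n$ in Theorem \ref{main}. Distinct rows of a Hadamard or weighing matrix have inner product zero. For the incidence matrix of a symmetric design, these inner products take one value in $\{0,\dots,n\}$. For the adjacency matrix of a strongly regular graph they take at most two values in this set. There are at most $(n+1)^2$ choices of the values.\epf

\section{Proofs of Results in Section \ref{ldp}}\label{proofldp}

Subsection \ref{sub1} derives the eigenvalue results from Theorem \ref{main}. Subsection \ref{sub2} applies Lemma \ref{finger} directly.

\subsection{Proofs of Theorem \ref{spectrum} and Corollary \ref{rate}}\label{sub1}

\pf{Proof of Theorem \ref{spectrum}} We may assume that $\ep$ is small, since otherwise the bound exceeds one for large $C$. On the first event, $W-pI$ lies in the set $\mathcal K$ of symmetric matrices of trace norm at most $\ep n\sqrt{np}$.

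Sudakov's inequality states that a set of Gaussian width $w$ can be covered by $\exp(Cw^2/t^2)$ Euclidean balls of radius $t$. A standard Gaussian $n\times n$ matrix has expected operator norm at most $2\sqrt n$, so the width of $\mathcal K$ is at most $2\ep n^2\sqrt p$. Thus $\mathcal K$ is covered by $\exp(C\ep n^2)$ Hilbert--Schmidt balls of radius $n\sqrt{\ep p}$.

Suppose that $W-pI$ lies in the ball with center $G$. For $a<b$, let $z_{ab}$ be the number $(W_{ab}-G_{ab})/(\ep^{1/4}\sqrt p)$ rounded toward zero. Then
\[
\sum_{a<b}|z_{ab}|\le\sum_{a<b}z_{ab}^2\le\sqrt\ep\,n^2 .
\]
By Lemma \ref{count}(iii), there are at most $\exp(C\ep^{1/4}n^2)$ such arrays. Given $G$ and the array, each $W_{ab}$ lies in a fixed $\ep^{1/4}$-thin set. By Theorem \ref{main}, the first event therefore contains at most
\[
\exp\Big(C\ep^{1/4}n^2+\frac{Cp^2}{\log(1/\ep)}\Big)\le\exp\Big(\frac{C'p^2}{\log(1/\ep)}\Big)
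\]
matrices.

Since $\tr W=np$, we have $\lambda_{min}\le p\le\lambda_{max}$. On the second event, therefore, $|\lambda_i-p|\le(\kappa_n^2-1)p\le3\ep\sqrt{np}$ for every $i$. So the second bound follows from the first.\epf

\pf{Proof of Corollary \ref{rate}} The measure $\hat\mu_n$ is carried by $[0,\infty)$ and has mean one. Hence
\[
\int|t-1|\,d\hat\mu_n=2\int(1-t)_+\,d\hat\mu_n .
\]
The function $(1-t)_+$ is bounded and continuous on $[0,\infty)$. So on $\{\hat\mu_n\in O_\ep\}$ the left side is bounded by a quantity that tends to zero with $\ep$. Theorem \ref{spectrum} gives the upper bound.

Kronecker products give Hadamard matrices of all orders $2^i12^j$. Since $\log12/\log2$ is irrational, there is such an order $m\ge p$ with $m/p\to1$. For an $n\times p$ submatrix of this Hadamard matrix, $W-mI$ has rank at most $m-p=o(n)$. Its measure $\hat\mu_n$ converges weakly to $\delta_1$. Thus $P(\hat\mu_n\in O_\ep)\ge2^{-np}$ for all large $n$.\epf

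\subsection{Proofs of Theorems \ref{general} and \ref{normal}}\label{sub2}

\pf{Proof of Theorem \ref{general}} With probability $\rho^{np}$, all entries equal a given largest atom. This gives the lower bound.

For the upper bound, round the entries toward zero to multiples of $p^{-2}$. The rounded rows have a common finitely supported law $\mu$ on $\B$, and each $W_{ab}$ changes by at most $2/p$. On the event in question, the inner products of the rounded rows lie in fixed $\ep'$-thin sets, where $\ep'=\max\{6\ep,p^{-1/1000}\}$. The assumptions imply that $n\to\infty$, $\ep'\to0$ and $n\log(1/\ep')/p\to\infty$.

Fix $\delta\in(0,1/4]$. For large $p$, apply case (I) of Lemma \ref{finger} with $\ep'$, $\mu_b=\mu$ and $T=\lceil\delta n\rceil$. By (b), $\mu(E_b)\le\delta^p$ for large $p$.

Set $\rho_\delta=\sup_t\nu([t-3\sqrt\delta,t+3\sqrt\delta])$. By compactness, $\rho_\delta\downarrow\rho$ as $\delta\downarrow0$. A point in a ball of radius $2\delta\sqrt p$ differs from the center by more than $2\sqrt\delta$ in at most $\delta p$ coordinates. So the ball has $\mu$-mass at most $(e/\delta)^{\delta p}\rho_\delta^{(1-\delta)p}$. By (a) and Lemma \ref{count}(i), for large $p$,
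\[
\mu(D_b\cup E_b)\le3T\beta_\delta^p,\qquad\mbox{where}\quad\beta_\delta=\delta+(3e^2/\delta^2)^\delta\rho_\delta^{1-\delta}.
\]

Fix the indices $a_1,\dots,a_T$ and condition on the corresponding rows. This determines all the sets $D_b$ and $E_b$. The other rows, at least $n-T$ in number, remain independent with law $\mu$. By (c) and a union bound over the indices, the probability is at most $n^T(3T)^n\min\{\beta_\delta,1\}^{p(n-T)}$, uniformly in $G$. Take the $np$-th root, let $p\to\infty$, and then let $\delta\downarrow0$. Since $\beta_\delta\to\rho$, the theorem follows.\epf

\pf{Proof of Theorem \ref{normal}} The $2^{n(n+1)/2}$ symmetric sign matrices are normal, which gives the lower bound.

Let $p=2n$ and $\Theta=\mathrm{diag}(I_n,-I_n)$. Let $V_a\in\{\pm1\}^p$ consist of the $a$-th row of $X$ followed by its $a$-th column. If $X$ is normal, then $\ip{V_a}{\Theta V_b}=0$ for all $a$ and $b$.

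Fix a small $\delta>0$. For large $n$, apply case (II) of Lemma \ref{finger} with $J_{ab}=\{0\}$, $\ep=p^{-1/1000}$, $T=\lceil\delta n\rceil$ and $\mu_b$ uniform on $\{\pm1\}^p$. Then $\mu_b(E_b)<2^{-p}$, so $E_b$ is empty. By (a) and Lemma \ref{count}(ii), for large $n$,
\[
|D_b\cap\{\pm1\}^p|\le2Te^{\delta p}\,2^{(1/2+\delta)p}e^{\varphi(\delta)p}\le2^{(1+\chi(\delta))n},
\]
where $\chi(\delta)\to0$ as $\delta\downarrow0$.

We use Shearer's inequality (Chung et al (1986)): if every coordinate belongs to at least two of a collection of index sets, then the squared size of a finite family of vectors is at most the product of the sizes of its projections to those sets. Each off-diagonal entry of $X$ occurs in exactly two of the vectors $V_b$. Allowing a factor $2^n$ for the diagonal, at most $2^{n+(1+\chi(\delta))n^2/2}$ matrices satisfy $V_b\in D_b$ for all $b$.

There are at most $(n4^n)^T=2^{(2\delta+o(1))n^2}$ fingerprints. By (c), and since $\delta$ is arbitrary, the number of normal sign matrices is at most $2^{(1/2+o(1))n^2}$.\epf

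\section{Appendix}

This section contains the counting facts used above.

\begin{lemma}\label{count}
Let $0<\delta\le1/2$.

(i) A $(\delta p,\delta)$-tube is covered by at most $(3/\delta)^{\delta p}$ balls of radius $2\delta\sqrt p$. For a finite set $\X\subset[-1,1]$, it contains at most $\exp(C\delta p\log(1/\delta))$ points of $\X^p$.

(ii) A $(d,\delta)$-tube contains at most $2^de^{\varphi(\delta)p}$ points of $\{\pm1\}^p$. Here $\varphi$ does not depend on $d$ or $p$, and $\varphi(\delta)\to0$ as $\delta\downarrow0$.

(iii) The number of $z\in\mathbb Z^N$ with $\sum_i|z_i|\le sN$ is at most $\exp(CsN\log(1/s))$ if $0<s\le1/2$, and at most $(8s)^N$ if $s\ge2$.
\end{lemma}

\pf{Proof} (i) The projection of $\B$ onto the affine subspace lies in a ball of radius $\sqrt p$ and dimension at most $\delta p$. This ball has a $\delta\sqrt p$-net of size at most $(3/\delta)^{\delta p}$, which gives the covering. Two points of $\X^p$ in a ball of radius $2\delta\sqrt p$ differ in at most $C\delta^2p$ coordinates. So such a ball contains at most $\delta^{-C\delta^2p}(1+\delta|\X|)^p\le e^{C'\delta p}$ of them.

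(ii) We may assume that $\delta$ is small and $d<p$. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the direction of the affine subspace. Its rank is some $m\ge p-d$. The principal $m\times m$ minors of $\Pi$ sum to one, so $\det\Pi_{SS}\ge2^{-p}$ for some index set $S$ of size $m$. The eigenvalues of $\Pi_{SS}$ lie in $(0,1]$. Hence at most $p/\log_2(1/\delta)$ of them are below $\delta$. Let $H$ be the span of the corresponding eigenvectors.

There are at most $2^d$ ways to fix the coordinates outside $S$. If two points $x$ and $x'$ of the tube agree outside $S$, then $y=x-x'$ satisfies $y^T\Pi y\le4\delta^2p$. Thus $y$ is within distance $2\sqrt{\delta p}$ of $H$. All such points therefore lie in a single $(\delta'p,\delta')$-tube, where $\delta'=\max\{2\sqrt\delta,1/\log_2(1/\delta)\}$. Now apply (i).

(iii) For every $t\in(0,1)$ the number is at most $t^{-sN}\big((1+t)/(1-t)\big)^N$. Take $t=s$ in the first case and $t=1-1/s$ in the second.\epf

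\section*{References}
\small
\newcommand{\rf}{\par\noindent\hangindent 25pt}

\rf Austin, T. (2018). Measure concentration and the weak Pinsker property. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 128.

\rf Balogh, J., Morris, R. and Samotij, W. (2015). Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28.

\rf Ben Arous, G. and Guionnet, A. (1997). Large deviations for Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory Related Fields} 108.

\rf Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178.

\rf Bordenave, C. and Caputo, P. (2014). A large deviation principle for Wigner matrices without Gaussian tails. \emph{Ann. Probab.} 42.

\rf Chakrabarti, A. and Regev, O. (2012). An optimal lower bound on the communication complexity of Gap-Hamming-Distance. \emph{SIAM J. Comput.} 41.

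\rf Chung, F. R. K., Graham, R. L., Frankl, P. and Shearer, J. B. (1986). Some intersection theorems for ordered sets and graphs. \emph{J. Combin. Theory Ser. A} 43.

\rf Cook, N. A., Ducatez, R. and Guionnet, A. (2023). Full large deviation principles for the largest eigenvalue of sub-Gaussian Wigner matrices. arXiv:2302.14823.

\rf Cugliandolo, L. F., Kurchan, J., Parisi, G. and Ritort, F. (1995). Matrix models as solvable glass models. \emph{Phys. Rev. Lett.} 74.

\rf de Launey, W. and Levin, D. A. (2010). A Fourier-analytic approach to counting partial Hadamard matrices. \emph{Cryptogr. Commun.} 2.

\rf Deneanu, A. and Vu, V. (2019). Random matrices: probability of normality. \emph{Adv. Math.} 346.

\rf Eldan, R. (2020). Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176.

\rf Esseen, C. G. (1966). On the Kolmogorov--Rogozin inequality for the concentration function. \emph{Z. Wahrsch. Verw. Gebiete} 5.

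\rf Ferber, A., Jain, V. and Zhao, Y. (2022). On the number of Hadamard matrices via anti-concentration. \emph{Combin. Probab. Comput.} 31.

\rf Guionnet, A. (2022). Rare events in random matrix theory. \emph{Proc. Int. Cong. Math. 2022}, Vol. 2.

\rf Guionnet, A. and Husson, J. (2020). Large deviations for the largest eigenvalue of Rademacher matrices. \emph{Ann. Probab.} 48.

\rf Hiai, F. and Petz, D. (1998). Eigenvalue density of the Wishart matrix and large deviations. \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 1.

\rf Jiang, H., Lee, Y. T. and Vempala, S. S. (2020). A generalized central limit conjecture for convex bodies. In \emph{Geometric Aspects of Functional Analysis}. Springer.

\rf Jiang, T. and Li, D. (2015). Approximation of rectangular beta-Laguerre ensembles and large deviations. \emph{J. Theoret. Probab.} 28. arXiv:1309.3882.

\rf Kleitman, D. J. and Winston, K. J. (1982). On the number of graphs without 4-cycles. \emph{Discrete Math.} 41.

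\rf Littlestone, N. and Warmuth, M. K. (1994). The weighted majority algorithm. \emph{Inform. and Comput.} 108.

\rf Rao, A. and Yehudayoff, A. (2022). Anticoncentration and the exact Gap-Hamming problem. \emph{SIAM J. Discrete Math.} 36.

\rf Saxton, D. and Thomason, A. (2015). Hypergraph containers. \emph{Invent. Math.} 201.

\end{document}
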